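\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title{Foliated hyperbolicity of complements of generic hypersurfaces of
linear degree in projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $D\subset\PP^n_{\CC}$ be a very general hypersurface of degree $d\geq4n-2$.
We prove that every foliation, of any rank and with any singularities, on any
subvariety of $\PP^n\setminus D$ is of logarithmic general type, and that no
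entire curve in $\PP^n\setminus D$ is a leaf of a foliation or web by curves on
a subvariety.
\end{abstract}

\section{Introduction}

The logarithmic form of Kobayashi's conjecture \cite{Ko70} is the following.

\begin{conjecture}\label{conj}
For $n\geq2$, the complement of a generic hypersurface $D\subset\PP^n$ of degree
$d\geq2n+1$ is hyperbolic.
\end{conjecture}

Rousseau \cite{Rou07} proved that entire curves in the complement are
algebraically degenerate when $n=3$ and $d\geq586$. Hyperbolicity in large
degree is due to Siu \cite{Siu15} and Brotbek--Deng \cite{BD19}. For the
hypersurfaces themselves, B\'erczi and Kirwan \cite{BK24} reached a bound of
order $n^4$. In the conjectured degrees there are two recent results.

\bigskip

\textbf{Theorem (Guo--Hou--Xie \cite{GHX1,GHX2}). }\textit{Conjecture
\ref{conj} holds for almost every $D$ in the sense of measure. For $n=2$ it holds
for $D$ in a nonempty Zariski open set.}

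\bigskip

A set of measure zero need not lie in a countable union of proper subvarieties,
so for $n\geq3$ this does not cover the very general hypersurface. In dimension
two, the passage from differential equations to algebraic degeneracy goes
through leaves of foliations, starting with the theorem of McQuillan \cite{McQ98}
and its logarithmic version \cite{EG03}. Extensions to higher dimension, such as
\cite{GPR13}, put hypotheses on the singularities of the foliation. Here we treat
leaves in every dimension, with no such hypothesis, in a degree linear in $n$.

Throughout, $D=(s=0)$ is called \emph{generic} if the coefficients of $s$ are
algebraically independent over $\mathbb{Q}$. Let $f:\CC^r\to\PP^n$ be holomorphic
of generic rank $r\geq1$. We call $f$ a \emph{leaf} if the Zariski closure of its
tangent lift to the Grassmann bundle $\mathrm{Gr}(r,T_{\PP^n})$ has the same
dimension as the Zariski closure of its image. In other words, $f$ is tangent to
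an algebraic field of $r$-planes, possibly singular and multivalued, on the
Zariski closure of its image.

\begin{theorem}\label{ta}
Let $D\subset\PP^n$, $n\geq2$, be generic of degree $d\geq4n-2$. Then no leaf
$f:\CC^r\to\PP^n$ omits $D$. Moreover, for every leaf not contained in $D$ there
is a constant $C$ such that
\[
T_f(t)\leq C\,N^{[1]}_f(t,D)+O(\log^+T_f(t)+\log t)
\]
outside a set of radii $t$ of finite measure. For Zariski dense leaves, $d\geq3n$
suffices.
\end{theorem}

Here $T_f$ is the characteristic function and $N_f^{[1]}$ is the counting
function without multiplicities. In $\PP^3$ the two bounds are $10$ and $9$.

Behind this lies an algebraic statement. Let $Y$ be a smooth projective variety,
$B\subset Y$ a reduced divisor and $V\subset T_Y(-\log B)$ a saturated subsheaf
of rank $r\geq1$. We put $K_V=(\bigwedge^rV)^*$. If $V$ is a foliation, this is
its logarithmic canonical bundle. We do not assume that $V$ is integrable.

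\begin{theorem}\label{tb}
Let $D\subset\PP^n$, $n\geq2$, be generic of degree $d$. Let $\pi:Y\to\PP^n$ be
generically finite onto its image, with $\pi(Y)\not\subset D$ and
$\pi^{-1}(D)\subset B$, and put $p=\dim Y$. If $d\geq4n-\max(p,2)$, then $K_V$ is
big for every $V$ as above, and $\vol(K_V)\geq1$.
\end{theorem}

For $V=T_Y(-\log B)$, bigness says that the subvarieties of $\PP^n\setminus D$ are
of logarithmic general type. This case is due to Pacienza and Rousseau
\cite{PR07}, who obtain it for $d\geq2n+1$. For the other subsheaves, the theorem
of Campana and P\u{a}un \cite{CP19} then gives the pseudo-effectivity of $K_V$
when $B$ has normal crossings. Bigness does not follow from hyperbolicity. It
fails for the natural foliations on products of curves and on quotients of
polydiscs, and these foliations are the standard obstruction to the method of jet
differentials \cite{DR15}.

We do not settle Conjecture \ref{conj} for very general $D$. Our bound is $4n-2$
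rather than $2n+1$, and Theorem \ref{ta} says nothing about entire curves whose
tangent direction is transcendental over their position (see Remark \ref{limits}).

The proof has two ingredients.

The first is a resultant. From pairs of functions with poles on $B$ it produces
sections of $wK_V$ with poles of order $m$, where $m/w$ is as small as we like.
The gain is the harmonic sum familiar from the work of Green--Griffiths
\cite{GG80} and Demailly \cite{De11}. When the two functions in each pair are
inverse to each other, the resultant is the $w$-th power of a logarithmic form.

The second is a degeneration of $D$ to a union of hyperplanes, a device used in
this subject by Zaidenberg \cite{Za89} and Chen \cite{Ch04}. We choose the
degeneration according to $Y$. The complement of $D$ has no nonconstant units and
no logarithmic $1$-forms, so the forms on the complement of the hyperplanes do not
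deform. Their high powers, written as resultants, do deform, at the cost of a
pole of small relative order.

\section{Jets along a subsheaf of the tangent sheaf}

We use the Green--Griffiths jets of a directed variety \cite{De11} in algebraic
form. Let $K$ be a field of characteristic zero and
$\theta=(\theta_1,\dots,\theta_r)$ a tuple of derivations of $K$. Take variables
$u^a_j$, $1\leq a\leq r$, $j\geq1$, and give $u^a_j$ the weight $j$. Define a
derivation $\delta_\theta$ of $K[u]$ by
\[
\delta_\theta h=\sum_a\theta_a(h)\,u^a_1\quad(h\in K),\qquad
\delta_\theta u^a_j=u^a_{j+1}.
\]
For $h\in K$ and $j\geq1$, the polynomial $\delta^j_\theta h$ is homogeneous of
weight $j$. Its coefficients are universal integral linear combinations of the
derivatives $\theta_{a_1}\cdots\theta_{a_i}h$ with $1\leq i\leq j$.

\begin{lemma}\label{frame}
Let $K\subset K'$, and let $\theta'_1,\dots,\theta'_r$ be derivations of $K'$ with
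$\theta'_a|_K=\sum_bA_{ab}\theta_b$ for some $A\in GL_r(K')$. There is a graded
$K'$-automorphism $\alpha$ of $K'[u]$ such that
\[
\alpha(u^b_j)=\sum_aA_{ab}u^a_j+(\text{a polynomial in the }u^a_i,\ i<j)
\]
and $\alpha(\delta^j_\theta h)=\delta^j_{\theta'}h$ for all $h\in K$ and all $j$.
\end{lemma}

\begin{proof}
Put $\alpha(u^b_j)=\delta_{\theta'}^{j-1}\bigl(\sum_aA_{ab}u^a_1\bigr)$. This has
weight $j$ and the stated triangular form, so it defines a graded automorphism.
The identity $\alpha\circ\delta_\theta=\delta_{\theta'}\circ\alpha$ holds on $K$
and on the variables, hence on $K[u]$.
\end{proof}

\section{Resultants of jets}

Fix $k\geq1$, and keep only the $2kr$ variables $u^a_j$ with $j\leq2k$. Put
\[
\Delta=\prod_{j=k+1}^{2k}j^{2r},\qquad
w=\Delta\sum_{j=1}^{2k}\frac1j,\qquad
m=2r\Delta\sum_{j=k+1}^{2k}\frac1j .
\]
These are integers, because every $j\leq2k$ has a multiple in $(k,2k]$. Since
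$m\leq2r\Delta$, we have
\begin{equation}\label{ratio}
m/w\longrightarrow0\qquad(k\to\infty).
\end{equation}

Consider systems $G=(G_{a,j},G'_{a,j})$, $1\leq a\leq r$, $k<j\leq2k$, of $2kr$
polynomials in these variables, with $G_{a,j}$ and $G'_{a,j}$ homogeneous of
weight $j$. The substitution $u^a_j=(y^a_j)^j$ turns them into ordinary forms of
degree $j$ in $2kr$ variables. Let $\rho(G)$ be the resultant of these forms. We
use its classical properties \cite[Chapter 13]{GKZ}:
\begin{itemize}
\item It is a polynomial over $\mathbb{Z}$, homogeneous of degree $\Delta/j$ in
the coefficients of each member of weight $j$. Its total degree is therefore $m$.
\item It vanishes exactly when the system has a nonzero solution over an
algebraic closure.
\item It is multiplied by $\lambda^\Delta$ when one variable $y$ is replaced by
$\lambda y$.
\end{itemize}

For $P=(P_1,\dots,P_r)$ and $Q=(Q_1,\dots,Q_r)$ in $K^r$, define
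\[
R_\theta(P,Q)=\rho\bigl(\delta^j_\theta P_a,\ \delta^j_\theta Q_a\bigr)\in K .
\]
This is a universal homogeneous polynomial of degree $m$ in the derivatives of
order at most $2k$ of the $P_a$ and the $Q_a$. For example, if $r=k=1$ then $w=6$,
$m=4$, and $R_\theta=(\theta P\,\theta^2Q-\theta Q\,\theta^2P)^2$.

\begin{lemma}\label{cov}
In the situation of Lemma \ref{frame}, for $P,Q\in K^r$,
\[
R_{\theta'}(P,Q)=(\det A)^w\,R_\theta(P,Q).
\]
\end{lemma}

\begin{proof}
We work over an algebraic closure of $K'$. The group of graded automorphisms of
the polynomial ring in our $2kr$ variables is the semidirect product of
$(GL_r)^{2k}$ and a unipotent group, so it is connected. It acts linearly on the
space of systems $G$ and preserves the zero set of $\rho$. It therefore preserves
each irreducible factor of $\rho$ up to a scalar, and
$\rho(\alpha G)=\chi(\alpha)\rho(G)$ for a character $\chi$.

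A character is trivial on the unipotent radical, so $\chi=\prod_j(\det A_j)^{e_j}$,
where $A_j$ is the linear part in weight $j$. Replacing $u^1_j$ by
$\lambda^ju^1_j$ amounts to replacing $y^1_j$ by $\lambda y^1_j$. Hence
$je_j=\Delta$. For the automorphism of Lemma \ref{frame} every $\det A_j$ equals
$\det A$, and $\sum_je_j=w$.
\end{proof}

\begin{lemma}\label{units}
There is a nonzero integer $c$, depending only on $k$ and $r$, with the following
property. If $P_aQ_a=1$ for all $a$ and $J=\det(\theta_aP_b/P_b)\neq0$, then
\[
R_\theta(P,Q)=c\,J^w .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{cov} we may assume that $(\theta_aP_b/P_b)$ is the identity matrix.
Then $\delta_\theta P_a=u^a_1P_a$ and $\delta_\theta Q_a=-u^a_1Q_a$. It follows that
\[
\delta^j_\theta P_a=P_a\,E_j(u^a),\qquad \delta^j_\theta Q_a=Q_a\,E_j(-u^a),
\]
where $\sum_{j\geq0}E_j(u)z^j/j!=\exp\bigl(\sum_{j\geq1}u_jz^j/j!\bigr)$. The
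resultant has the same degree in $G_{a,j}$ and in $G'_{a,j}$, so the factors $P_a$
and $Q_a$ cancel. Thus $R_\theta(P,Q)$ is the integer
$c=\rho\bigl(E_j(u^a),E_j(-u^a)\bigr)$.

To see that $c\neq0$, take a solution of this last system and put
$\varphi_a=\sum_{j\leq2k}u^a_jz^j/j!$. Modulo $z^{2k+1}$, both $e^{\varphi_a}$ and
$e^{-\varphi_a}$ are congruent to polynomials of degree at most $k$. The product
of these two polynomials has degree at most $2k$ and is congruent to $1$, so it
equals $1$. Both polynomials are therefore constant, and $\varphi_a=0$. The system
has only the zero solution.
\end{proof}

\begin{proposition}\label{sections}
Let $V\subset T_Y(-\log B)$ be saturated of rank $r$, and let $E$ be an effective
divisor supported in $B$. Let $P_a,Q_a\in H^0(Y,\cO_Y(E))\subset\CC(Y)$, and let
$\theta$ be a rational frame of $V$. Then
\[
R(P,Q)=R_\theta(P,Q)\,(\theta_1\wedge\dots\wedge\theta_r)^{-w}
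\]
does not depend on $\theta$, and is a global section of $wK_V+mE$.
\end{proposition}

\begin{proof}
Independence of the frame is Lemma \ref{cov}. Outside a set of codimension two,
$V$ has local frames consisting of logarithmic vector fields, and these preserve
$\cO_Y(E)$. In such a frame the coefficients of $\delta^j_\theta P_a$ and
$\delta^j_\theta Q_a$ are local sections of $\cO_Y(E)$. So $R_\theta(P,Q)$ is a
local section of $\cO_Y(mE)$. The section extends across codimension two.
\end{proof}

\section{Degeneration to hyperplanes}

In this section we assume the hypotheses of Theorem \ref{tb}. Choose an
algebraically closed field $L\subset\CC$, of finite transcendence degree over
$\mathbb{Q}$, over which $s$, $Y$, $\pi$, $B$ and $V$ are defined. Let $K$ be the
function field of $Y$ over $L$, and let $x\in\PP^n(K)$ be the point given by
$\pi$. The extension $K/L(x)$ is finite.

We first describe the arrangements to be avoided. Consider the tuples
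$(z,\ell_1,\dots,\ell_d)$, formed by a point of $\PP^n$ and $d$ hyperplanes not
containing it, for which there are vectors $b,b',b''$, with $b$ and $b'$ not
proportional to $z$, such that
\begin{equation}\label{quadric}
\ell_i(b)\,\ell_i(b')=\ell_i(z)\,\ell_i(b'')\qquad(1\leq i\leq d).
\end{equation}
If $p=1$ we also require $b=b'$. Let $\Sigma$ be the Zariski closure of this set
in the space of tuples with all $\ell_i(z)\neq0$. It is defined over $\mathbb{Q}$
and is invariant under $PGL_{n+1}$. Quadrics through the points $\ell_i$ of the
dual space are a known obstruction to the ampleness of the logarithmic cotangent
bundle of an arrangement \cite{DaR24}. Quadrics of rank at most four, and the
number $4n-2$, occur in work of C. D\'erand on that question.

Let $o$ be the origin of the chart $Z_0\neq0$. Hyperplanes not containing $o$ are
written $\ell_i=1+\langle\beta_i,\cdot\rangle$ with $\beta_i\in\mathbb{A}^n$.

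\begin{lemma}\label{codim}
The fibre $\Sigma_o\subset(\mathbb{A}^n)^d$ has codimension greater than $n-p$.
\end{lemma}

\begin{proof}
By homogeneity it suffices to bound the dimension before taking the closure.
Changing $b''$ if necessary, we may take the first coordinates of $b$ and $b'$ to
be zero. Then (\ref{quadric}) says that all the $\beta_i$ lie on a hypersurface
\[
\langle\beta,b\rangle\langle\beta,b'\rangle=(\text{an affine function of }\beta),
\qquad b,b'\neq0 .
\]
These hypersurfaces depend on $2(n-1)+(n+1)=3n-1$ parameters, or on $2n$
parameters if $b=b'$. For $p\geq2$ the codimension is thus at least
$d-3n+1>n-p$. For $p=1$ it is at least $d-2n\geq2n-2>n-1$.
\end{proof}

Translating $D$ and $\pi$ by an element of $PGL_{n+1}(\CC)$ does not affect what
we want to prove. We translate by an element which is generic over $L$, and then
enlarge $L$. The Zariski closure $W$ over $\Qb$ of the point $(x,[s])$ is now
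invariant under $PGL_{n+1}$. We write $x=(x_1,\dots,x_n)$ in the chart $Z_0\neq0$,
and regard $s$ as a polynomial on this chart, normalized by $s(o)=1$.

\begin{lemma}\label{val}
There are affine forms $\ell_1,\dots,\ell_d$ over $\Qb$ and a valuation $v$ of $K$,
trivial on $\Qb$, with the following properties. A bar denotes reduction.
\begin{enumerate}
\item[(i)] The $x_i$ and the coefficients of $s$ lie in $\cO_v$, and
$\bar s=\ell_1\cdots\ell_d$.
\item[(ii)] The residue field of $L$ is $\Qb$. The residue field $\bar K$ of $K$ is
algebraic over $\Qb(\bar x)$ and has transcendence degree $p$.
\item[(iii)] All $\ell_i(\bar x)$ are nonzero, and
$(\bar x,\ell_1,\dots,\ell_d)\notin\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $[s]$ is generic and $x$ has transcendence degree $p$ over $L$, the variety
$W$ has codimension at most $n-p$ in $\PP^n\times|\cO(d)|$. Let $S$ be the affine
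space of polynomials of degree at most $d$ with constant term $1$, and let
$W_o\subset S$ be the part of the fibre of $W$ over $o$ which lies in $S$. Because
$W$ is invariant and $s(x)\neq0$, the set $W_o$ is nonempty, and its components
have codimension at most $n-p$. It is closed and stable under the substitutions
$z\mapsto\lambda z$. Letting $\lambda$ tend to $0$, we see that it contains the
constant polynomial $1$.

The product map
\[
\mu:(\mathbb{A}^n)^d\to S,\qquad
(\beta_i)\mapsto\prod_i\bigl(1+\langle\beta_i,\cdot\rangle\bigr),
\]
sends $0$ to $1$. Hence $\mu^{-1}(W_o)$ is nonempty. As $S$ is smooth, this
preimage has codimension at most $n-p$. By Lemma \ref{codim} it has a $\Qb$-point
$(\ell_i)$ outside $\Sigma_o$.

Thus $(o,\ell_1\cdots\ell_d)$ is a specialization of $(x,s)$ over $\Qb$. Extend it
to a place of $K$ with values in $\Qb$, and let $\cO_L$ be the valuation ring of
the restriction of this place to $L$. The scheme $\operatorname{Spec}\cO_L[x]$ is
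integral and of finite type over $\cO_L$. Its generic fibre has dimension $p$, and
its special fibre contains $o$. For an irreducible scheme of finite type which is
surjective over a valuation ring, the special fibre is equidimensional of the same
dimension as the generic fibre \cite[Tag 0B2J]{St}. So the special fibre has a
component of dimension $p$ through $o$.

Let $v$ be a valuation of $K$ dominating the local ring at the generic point of
this component. It extends $\cO_L$ and satisfies (i). The field $\Qb(\bar x)$ has
transcendence degree $p$, which is the largest possible for $\bar K$. This gives
(ii). Finally $o$ is a specialization of $\bar x$, so (iii) follows from the choice
of the $\ell_i$.
\end{proof}

\begin{lemma}\label{red}
The subsheaf $V$ has a rational frame $\theta_1,\dots,\theta_r$, defined over $K$,
which preserves $\cO_v$ and its maximal ideal, and whose reductions $\bar\theta_a$
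are linearly independent derivations of $\bar K$ over $\Qb$.
\end{lemma}

\begin{proof}
Renumber so that $\bar x_1,\dots,\bar x_p$ are algebraically independent. On
$K_0=L(x_1,\dots,x_p)$ the valuation $v$ is then the Gauss valuation. Its ring
$\cO_0$ is preserved by the partial derivatives $\partial_i=\partial/\partial x_i$,
$i\leq p$.

The value group of $K_0$ is that of $L$, hence divisible, and the residue
characteristic is zero. So the finite extension $K/K_0$ is unramified at $v$ and
has no defect. In other words $K$ embeds in the fraction field of the strict
henselization $\cO_0^{sh}$, with $\cO_v=K\cap\cO_0^{sh}$. Derivations extend
uniquely to \'etale algebras, so the $\partial_i$ preserve $\cO_0^{sh}$, and
therefore $\cO_v$. They also preserve its maximal ideal, which is generated by
elements of $L$. Their reductions are the derivations $\partial/\partial\bar x_i$.

Write a frame of $V$ as an $r\times p$ matrix in the basis $(\partial_i)$. Multiply
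it by the inverse of an $r\times r$ submatrix whose determinant has least
valuation. The new matrix has entries in $\cO_v$ and contains an identity block.
Its rows form the required frame.
\end{proof}

Consider the $r\times(d-1)$ matrix
\[
\Lambda=\Bigl(\bar\theta_a\log\frac{\ell_i(\bar x)}{\ell_d(\bar x)}\Bigr)_{a,i}.
\]
For $I\subset\{1,\dots,d-1\}$ of cardinality $r$, let $J_I\in\bar K$ be the
corresponding minor.

\begin{lemma}\label{gauss}
There are $I_0,\dots,I_p$ such that the $J_{I_j}$ are nonzero and the ratios
$g_j=J_{I_j}/J_{I_0}$, $1\leq j\leq p$, are algebraically independent over $\Qb$.
\end{lemma}

\begin{proof}
Suppose not. We claim that there are nonzero derivations $\xi,\eta$ of $\bar K$ over
$\Qb$ such that
\begin{equation}\label{mixed}
\eta\,\xi\log\bigl(\ell_i(\bar x)/\ell_d(\bar x)\bigr)=0\qquad\text{for all }i.
\end{equation}
If $\Lambda$ has rank less than $r$, a nonzero combination $\xi$ of the
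$\bar\theta_a$ kills all the $\ell_i/\ell_d$, and we take $\eta=\xi$. Otherwise,
choose $J_{I_0}\neq0$. The ratios $J_I/J_{I_0}$ generate a field of transcendence
degree less than $p$, so some $\eta\neq0$ kills them all. By Cramer's rule every
entry of $\Lambda_{I_0}^{-1}\Lambda$ is zero or, up to sign, one of these ratios.
Take for $\xi$ the combination of the $\bar\theta_a$ which gives the first row of
this matrix. This proves the claim.

Put $z=(1,\bar x)$ and regard the $\ell_i$ as linear forms. By (\ref{mixed}),
\[
\kappa=\eta\,\xi\log\ell_i(z)
=\frac{\ell_i(\eta\xi z)}{\ell_i(z)}-\frac{\ell_i(\eta z)\,\ell_i(\xi z)}{\ell_i(z)^2}
\]
does not depend on $i$. Hence
\[
\ell_i(\eta z)\,\ell_i(\xi z)=\ell_i(z)\,\ell_i(\eta\xi z-\kappa z)
\qquad(1\leq i\leq d).
\]
The vectors $\eta z$ and $\xi z$ are nonzero, because $\bar K$ is algebraic over
$\Qb(\bar x)$. Their first coordinate is zero, so they are not proportional to
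$z$. If $p=1$ they are proportional to each other. After rescaling, this is a
relation (\ref{quadric}), contrary to Lemma \ref{val}(iii).
\end{proof}

We now lift the units $\ell_i/\ell_d$ and their inverses separately. For $i<d$ put
\[
P_i=\frac{\ell_i\prod_{j\neq d}\ell_j}{s},\qquad
Q_i=\frac{\ell_d\prod_{j\neq i}\ell_j}{s}.
\]
These are regular functions on $\PP^n\setminus D$ with at most a simple pole along
$D$. Let $E=\pi^*D$. For each $k$, Proposition \ref{sections} gives sections
\[
R_j=R\bigl((P_i)_{i\in I_j},(Q_i)_{i\in I_j}\bigr)\in H^0(Y,wK_V+mE),
\qquad0\leq j\leq p .
\]

\begin{proposition}\label{degree}
For every $k$, the rational map
$\Phi=(R_0:\dots:R_p):Y\dashrightarrow\PP^p$ is dominant, of degree at least $w^p$.
\end{proposition}

\begin{proof}
By Lemma \ref{val}, $P_i(x)$ and $Q_i(x)$ lie in $\cO_v$ and reduce to
$\ell_i/\ell_d$ and $\ell_d/\ell_i$, evaluated at $\bar x$. In the frame of Lemma
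\ref{red}, the resultants lie in $\cO_v$ and their formation commutes with
reduction. By Lemma \ref{units}, $R_j$ reduces to $cJ_{I_j}^w$. Therefore
$h_j=R_j/R_0$ reduces to $g_j^w$.

The $g_j^w$ are algebraically independent over the residue field $\Qb$ of $L$. So
the $h_j$ are algebraically independent over $L$, and $v$ restricts to the Gauss
valuation on $L(h_1,\dots,h_p)$, with residue field $\Qb(g_1^w,\dots,g_p^w)$. The
degree of an extension is at least its residue degree, whence
\[
\deg\Phi=[K:L(h_1,\dots,h_p)]
\geq[\Qb(g_1,\dots,g_p):\Qb(g_1^w,\dots,g_p^w)]=w^p.\qedhere
\]
\end{proof}

\section{Proof of theorems \ref{ta} and \ref{tb}}

\begin{proof}[Proof of Theorem \ref{tb}]
Let $Y'\to Y$ be a resolution of $\Phi$ and put $M=\Phi^*\cO(1)$. We keep the same
notation for divisors on $Y$ and their pullbacks to $Y'$. The class $M$ is nef,
$wK_V+mE-M$ is effective, and $M^p\geq w^p$ by Proposition \ref{degree}. Hence
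\[
\vol\Bigl(K_V+\frac mwE\Bigr)\geq1 .
\]
By (\ref{ratio}) and the continuity of the volume \cite[Theorem 2.2.44]{La04}, we
get $\vol(K_V)\geq1$.
\end{proof}

\begin{corollary}
If $D$ is generic of degree $d\geq4n-2$, no morphism from a product of two
positive-dimensional varieties to $\PP^n\setminus D$ is generically finite onto
its image.
\end{corollary}

\begin{proof}
Restricting to general curves, we may assume that both factors are smooth curves.
Let $Y$ be a blow-up of the product of their compactifications, at points of the
boundary, on which the map becomes a morphism to $\PP^n$. Let $B$ be the full
boundary and $V$ the saturated sheaf of vector fields tangent to the fibres of the
second projection. Choose a rational vector field on the first curve and view it
as a rational frame $\theta$ of $V$.

The functions $P_i,Q_i$ are regular on the open product, so they lie in a fixed
space $H^0(N_1\boxtimes N_2)$, with $N_1,N_2$ effective boundary divisors on the
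two curves. Differentiating by $\theta$ does not increase the poles in the second
variable. Hence the $R_j$ are sections of a line bundle of bidegree
$(O(w+m),O(m))$ on the product, by Proposition \ref{sections} applied there. Thus
$\deg\Phi=O((w+m)m)$. For large $k$ this contradicts Proposition \ref{degree}.
\end{proof}

A leaf may pass through the singularities of its foliation. For this reason we
derive Theorem \ref{ta} directly from Proposition \ref{degree}. The resultants are
differential polynomials, so they can be estimated along $f$ without reference to
these singularities.

\begin{proof}[Proof of Theorem \ref{ta}]
Let $f$ be a leaf not contained in $D$, and let $\mathcal{M}$ be the field of
meromorphic functions on $\CC^r$. Consider the subfield of $\mathcal{M}$ generated
over $\CC$ by affine coordinates of $f$ and by the ratios of the maximal minors of
their Jacobian matrix. As $f$ is a leaf, this subfield is finite over $\CC(f)$.
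Choose a smooth projective model $Y$ of it with a morphism $\pi:Y\to\PP^n$, and put
$B=\pi^{-1}(D)_{\rm red}$ and $p=\dim Y$.

The restrictions of $\partial/\partial z_1,\dots,\partial/\partial z_r$ to $\CC(Y)$
span a subspace of $\mathrm{Der}_{\CC}(\CC(Y))\otimes\mathcal{M}$ whose Pl\"ucker
point is defined over $\CC(Y)$. This subspace comes from a saturated subsheaf
$V\subset T_Y(-\log B)$ of rank $r$. In both cases of the theorem
$d\geq4n-\max(p,2)$, so Section 4 applies.

\medskip
\emph{Step 1: a big divisor.} Fix an ample divisor $H$ on $Y$ such that $H-K_V$ and
$H-E$ are ample. Let $M$ be as in the proof of Theorem \ref{tb}. For large $k$ we
have $m\leq w$, so $2wH-M$ is pseudo-effective. Since $M$, $E$ and $H$ are nef,
\[
M^{p-1}\cdot E\leq(2w)^{p-1}H^p,\qquad\text{whereas}\qquad M^p\geq w^p .
\]
Using (\ref{ratio}), fix $k$ so large that also $w>2^ppH^p\,m$. Then
$M^p>p\,M^{p-1}\cdot(2mE)$. By Siu's criterion \cite[Theorem 2.2.15]{La04},
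$M-2mE$ is big.

Choose $b\geq1$ such that $b(M-2mE)$ has a nonzero section. Its norm is bounded on
the compact variety $Y'$. In other words there is $g\in\CC(Y)^*$ such that, on a
dense Zariski open set,
\begin{equation}\label{bound}
|g|\left(\frac{\|Z\|^d}{|s(Z)|}\right)^{2bm}\leq C_1\max_j|R_j/R_0|^b ,
\end{equation}
where $Z$ denotes homogeneous coordinates of the image under $\pi$.

\medskip
\emph{Step 2: the resultants along $f$.} Let $F$ be a reduced representation of $f$,
and let $\sigma$ be an entire function defining the reduced divisor of $s(F)$. Let
$\hat R_j\in\mathcal{M}$ be the resultant of the functions $P_i\circ f$,
$Q_i\circ f$, $i\in I_j$, computed with the derivations $\partial/\partial z_a$. By
Lemma \ref{cov}, $\hat R_0\neq0$ and $\hat R_j/\hat R_0=R_j/R_0$.

The function $\hat R_j$ is holomorphic outside $(\sigma=0)$. Near a smooth point of
$(\sigma=0)$, take a local frame of the vector fields logarithmic along this
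divisor. In that frame the resultant is holomorphic after multiplication by
$s(F)^m$. The change from that frame to $(\partial/\partial z_a)$ has a determinant
with a simple pole. By Lemma \ref{cov}, $\sigma^ws(F)^m\hat R_j$ is therefore
entire.

Put $G=g\,\hat R_0^{\,b}\,\sigma^{bw}s(F)^{-bm}$. Inequality (\ref{bound}) becomes
\begin{equation}\label{bound2}
|G|\,\|F\|^{2bmd}\leq C_1\max_j\bigl|\sigma^ws(F)^m\hat R_j\bigr|^b .
\end{equation}
In particular $G$ is locally bounded, so it is a nonzero entire function.

\medskip
\emph{Step 3: averaging.} Let $\langle\cdot\rangle_t$ be the mean over the sphere of
radius $t\geq1$. By Jensen's formula, $\langle\log|G|\rangle_t$ is bounded below,
and up to bounded terms
\[
\langle\log\|F\|\rangle_t=T_f(t),\qquad\langle\log|\sigma|\rangle_t=N^{[1]}_f(t,D).
\]
So (\ref{bound2}) gives
\begin{equation}\label{mean}
2md\,T_f(t)\leq w\,N^{[1]}_f(t,D)
+\Bigl\langle\log\max_j|s(F)^m\hat R_j|\Bigr\rangle_t+O(1).
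\end{equation}

Each $\hat R_j$ is a homogeneous polynomial of degree $m$ in partial derivatives of
functions $\psi$ satisfying $|s(F)\psi|\leq C_2\|F\|^d$. For such a $\psi\neq0$, the
lemma on the logarithmic derivative (see \cite{Vi77} for $r>1$) gives
\[
\bigl\langle\log^+|\partial^\gamma\psi/\psi|\bigr\rangle_t=O(\log^+T_f(t)+\log t)
\]
outside a set of finite measure. The last mean in (\ref{mean}) is thus at most
$md\,T_f(t)+O(\log^+T_f(t)+\log t)$. This proves the inequality of the theorem, with
$C=w/(md)$.

Finally, suppose that $f$ omits $D$. We may take $\sigma=1$ and, after dividing $F$
by a $d$-th root of $s(F)$, also $s(F)=1$. The inequality gives $T_f(t)=O(\log t)$,
so $F$ is a polynomial map, of some degree $e\geq1$. Then
$T_f(t)=e\log t+O(1)$, and the $\hat R_j$ are polynomials of degree at most $mde$.
Now (\ref{mean}) yields $2mde\leq mde$, which is absurd.
\end{proof}

\begin{remark}\label{limits}
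Both theorems fail for $d\leq2n$, because some line then meets $D$ in at most two
points. So the best bound lies between $2n+1$ and $4n-2$.

The assumption that $f$ is a leaf is used in Lemmas \ref{red} and \ref{gauss}. For
a differential equation of higher order, $K$ would be transcendental over $L(x)$.
The reduced derivation could then kill $\bar x$, and the argument would give no
information.
\end{remark}

\end{document}
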